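# The switch chain without stability: sharp spectral gap, optimal mixing for heavy tails, and all directed degree sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three results on the switch chain. First, the switch graph of every graphical degree sequence has Laplacian gap at least 2, which is best possible. Second, the mixing time is $\Theta(M\log M)$, where $M$ is the degree sum, for a class containing all power-law sequences with exponent greater than 2 and all $d$-regular sequences with $d\le n^{1-\delta}$. Third, the directed switch chain mixes in polynomial time for every directed degree sequence. This proves the directed case of the Kannan–Tetali–Vempala conjecture.

## 1. Introduction

Let $\Omega$ be the set of simple graphs on $[n]$ with degree sequence $\mathbf d$, and assume $|\Omega|\ge2$. Let $M$ be the degree sum, $\Delta$ the maximum degree, and $J$ the sum of the $\Delta$ largest degrees.

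A *switch* replaces two disjoint edges by two disjoint non-edges on the same four vertices. The *switch graph* on $\Omega$ joins graphs that differ by a switch. By the Havel–Hakimi argument it is connected and has diameter at most $M$. Let $L$ be its unnormalised Laplacian, and let $\lambda(\mathbf d)$ be the smallest positive eigenvalue of $L$.

The chain of Gao and Greenhill [GG] picks two disjoint edges and one of the three matchings of their endpoints. Its transition matrix is
$$P=I-\frac{L}{3m_2},\qquad m_2=\binom{M/2}{2}-\sum_i\binom{d_i}{2}\le \frac{M^2}{8}.$$
The four-vertex version used in [E+, O] is $P_4=I-L/\big(12\binom n4\big)$. We write $t_{\rm mix}(\varepsilon)$ for the total variation mixing time, of $P$ unless stated otherwise.

### Previous results

* Gao and Greenhill [GG] proved $t_{\rm mix}(\varepsilon)\le12\Delta^{14}n^6M^{3+\alpha}(\frac12M\log M+\log\varepsilon^{-1})$ for $(8,\alpha)$-stable sequences. They showed that $\alpha=8$ works if $M>2J+18\Delta+56$, which covers power laws with exponent greater than 2. Polynomial mixing also holds for strongly stable [AK] and P-stable [E+] families.
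* The Kannan–Tetali–Vempala conjecture ([KTV]; see [E+, Conjecture 1.1]) predicts polynomial mixing for all bipartite, undirected and directed sequences. Fu, Qin and Wang [FQW] proved the bipartite case, with the sharp worst-case gap.
* A preprint of OpenAI [O] proves the undirected case. It gives $\lambda(\mathbf d)\ge1/(2n^2)$, and mixing time at most $2n^8$ for $P_4$.
* Robertson [R] proved mixing in $O(\Delta^2M\log M)$ steps when $M\ge C\Delta^8$. For bounded degrees this settled a conjecture from [CDG]. Regular bipartite graphs of fixed degree were treated earlier in [TY].
* For digraphs, polynomial mixing was known under degree or stability conditions [G, GS, GG], and more generally for P-stable families [E+, ELNS]. To our knowledge the general directed case was open.

### New results

**Theorem 1 (all undirected sequences).** Always $\lambda(\mathbf d)\ge2$, and for every $n\ge4$ some sequence attains equality. Consequently
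$$t_{\rm mix}(\varepsilon)\le\Big\lceil\tfrac3{16}M^2\big(\tfrac14M\log M+\log\varepsilon^{-1}\big)\Big\rceil,$$
and $P_4$ has mixing time at most $n^6/16$ at $\varepsilon=1/4$.

**Theorem 2 (optimal mixing).** There is an absolute constant $C_0$ such that, if $\eta:=C_0\sqrt{J/M}\,\log M<1$, then
$$t_{\rm mix}(\varepsilon)\le13M\log M\left\lceil\frac{\log(M/\varepsilon)}{\log(1/\eta)}\right\rceil
\qquad\text{and}\qquad t_{\rm mix}(1/4)\ge\frac M8\log\frac MJ .$$
In particular, if $J=O(M^{1-\delta})$ for a fixed $\delta>0$, then $t_{\rm mix}(1/4)=\Theta(M\log M)$.

Since $J\le\Delta^2$, this covers all sequences with $\Delta\le M^{1/2-\delta}$, and hence $d$-regular sequences with $d\le n^{1-\delta}$, for any fixed $\delta>0$. It removes the factor $\Delta^2$ from [R], whose regular range is $d=O(n^{1/7})$.

It also covers both classes of power-law sequences with exponent $\gamma>2$ in [GG]. There all degrees are positive and $O(ni^{1-\gamma})$ of them are at least $i$. With $\beta=1/(\gamma-1)<1$, the $j$th largest degree is $O((n/j)^\beta)$. So $J=O(n^\beta\Delta^{1-\beta})=O(n^{1-(1-\beta)^2})$, while $M\ge n$.

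Our digraphs have no loops or repeated arcs. The *lazy directed switch chain* holds with probability $1/2$. Otherwise it picks two distinct arcs uniformly and exchanges their heads, provided the result is again such a digraph. This chain can be reducible. The standard remedy is to also allow the reversal of an induced directed triangle.

**Theorem 3 (all directed sequences).** Fix any realisable in- and out-degree sequence with $n$ vertices and $m\ge 2$ arcs.

1. On each communicating class, the lazy directed switch chain has mixing time $O\big(n^{16}m^4(m\log m+\log\varepsilon^{-1})\big)$.
2. The graph on all realisations whose edges are switches and triangle reversals has Laplacian gap at least $c/(n^{16}m^2)$, for an absolute $c>0$. Hence every lazy symmetric chain that performs each such move with probability at least $1/\mathrm{poly}(n)$ mixes in polynomial time.

Theorem 1 refines the method of [C, FQW, O]. The inequality $H^2\succeq H$ of [O], combined with (1) below, would already give $\lambda\ge1$. The sharp constant comes from the stronger inequality $H^2\succeq2H$. Theorems 2 and 3 use different arguments, independent of those papers. We do not claim that the mixing exponents in Theorems 1 and 3 are optimal.

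### Two standard facts

Inner products use counting measure. Constants denoted by $C$, $c$ or $O(\cdot)$ in the proofs are absolute.

**(F1)** If a symmetric chain on $\Omega$ has all nontrivial eigenvalues at most $1-\gamma$ in absolute value, then its distance from uniform at time $t$ is at most $\frac12|\Omega|^{1/2}e^{-\gamma t}$.

**(F2)** (See [DS].) A *slice* is the set of $x\in\{0,1\}^k$ with exactly $p$ ones. Its function space is an orthogonal sum of non-isomorphic irreducible $S_k$-modules $V_\ell$, for $0\le\ell\le\min(p,k-p)$, of dimension $\binom k\ell-\binom k{\ell-1}$. The polynomials of degree at most $\ell$ form $V_0\oplus\dots\oplus V_\ell$. The operator $K=\frac12\sum_\tau(I-\tau)$, summed over all transpositions, acts on $V_\ell$ as $\ell(k+1-\ell)/2$. In particular $K\succeq k/2$ on functions of mean zero.

## 2. Proof of Theorem 1

A *cell* is a pair of distinct vertices. For a vertex pair $a$, the *$a$-fibre* of $G$ consists of the graphs in $\Omega$ that agree with $G$ except on cells joining $a$ to its complement. Its *singletons* are the outside vertices with exactly one neighbour in $a$. A member of the fibre is specified by which singletons are adjacent to the first vertex of $a$, so the fibre is a slice. Let $E_a$ average over $a$-fibres, and put
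$$h_a=I-E_a,\qquad H=\sum_ah_a .$$

For disjoint pairs $a,b$, define an involution $\sigma_{ab}$ of $\Omega$. If the edges between $a$ and $b$ form a perfect matching, it replaces them by the other perfect matching between $a$ and $b$. Otherwise it does nothing. Put $\Pi_{ab}=(I-\sigma_{ab})/2$ and $K_a=\sum_b\Pi_{ab}$.

On each $a$-fibre, $K_a$ is the operator $K$ of (F2). Nontrivial fibres have $k\ge2$, so
$$L=\sum_aK_a\succeq H. \tag{1}$$
For a vertex triple $T$ put $H_T=\sum_{a\subset T}h_a$. Since each $h_a$ is a projection,
$$H^2=H+\sum_T(H_T^2-H_T)+\sum_{(a,b):\,a\cap b=\emptyset}h_ah_b. \tag{2}$$

The next lemma is the three-row inequality of [FQW], transferred to graphs as in [O]. We include a short proof, whose second half is the coupling of [FQW].

**Lemma 4.** $H_T^2\succeq H_T$.

*Proof.* Fix all cells disjoint from $T=\{1,2,3\}$. This fixes the number of neighbours in $T$ of each outside vertex, and the number of edges inside $T$. Place labelled tokens on $T$ as follows.

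* An outside vertex with one neighbour in $T$ puts a positive token on that neighbour.
* An outside vertex with two neighbours in $T$ puts a negative token on its non-neighbour.
* If $T$ spans two edges, their common vertex gets an extra positive token. If $T$ spans one edge, the remaining vertex gets an extra negative token.

The graphs correspond bijectively to the placements in which, at each $i$, positive tokens outnumber negative ones by a fixed integer $\delta_i$. The operator $E_{\{i,j\}}$ resamples the tokens that are not on the third vertex. It suffices to show that if $g$ is nonconstant and $\sum_{a\subset T}E_ag=\mu g$, then $\mu\le2$.

Suppose first that $g'=g-\tau g\ne0$ for some transposition $\tau$ of two tokens of the same sign. As $\tau$ commutes with each $E_a$, we have $\sum_aE_ag'=\mu g'$. At any placement, some $a$ contains the positions of both tokens, and there $E_ag'=0$ by antisymmetry. At a maximum of $|g'|$ this gives $|\mu|\le2$.

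Otherwise $g$ depends only on the vector $y$ of numbers of negative tokens. Put $w_i(t)=1/(t!(t+\delta_i)!)$. After resampling $\{i,l\}$ with $y_i+y_l=s$, the new value $Z_s$ of $y_i$ has law proportional to $w_i(t)w_l(s-t)$. The weights are log-concave, so the likelihood ratio of $Z_{s+1}$ to $Z_s$ is increasing. The same holds for the other coordinate. Thus $Z_s\le Z_{s+1}\le Z_s+1$ under the quantile coupling.

Call two count vectors adjacent if they differ by some $e_i-e_j$. The feasible vectors have a fixed sum and satisfy $y_i\ge\max(0,-\delta_i)$, so they are connected under adjacency. Take an adjacent pair, differing by $e_i-e_j$, that maximises the difference $D>0$ in $g$. Resampling $\{i,j\}$ gives the same law from both. Each of the other two resamplings can be coupled to preserve adjacency. Hence $|\mu|D\le2D$. ∎

For disjoint $a,b$, let $N_{ab}$ act on each $a$-fibre as the orthogonal projection onto the indicator that the edges between $a$ and $b$ form a perfect matching. The following is a variant of the disjoint-pair estimate in [O].

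**Lemma 5.** $\langle h_af,h_bf\rangle\ge\|\Pi_{ab}f\|^2-\frac12\|N_{ab}h_af\|^2-\frac12\|N_{ba}h_bf\|^2$.

*Proof.* Let $O=[n]\setminus(a\cup b)$. Partition $\Omega$ into blocks by fixing the cells inside $a$, inside $b$ and inside $O$, and the numbers of neighbours in $a$ and in $b$ of each vertex of $O$. Each block is a union of $a$-fibres and a union of $b$-fibres.

Within a block, a graph is a triple $(B,S_a,S_b)$, listing its $a$–$b$, $a$–$O$ and $b$–$O$ edges. The size $|B|$ is fixed. Let $r$ and $c$ be the degree vectors of $B$ on $a$ and on $b$. The allowed $S_a$ depend only on $r$, and the allowed $S_b$ only on $c$. The operator $E_a$ conditions on $(c,S_b)$, and $E_b$ conditions on $(r,S_a)$.

Let $F_a$ average over $S_a$ alone, let $F_b$ average over $S_b$ alone, and write $\Pi=\Pi_{ab}$. These three projections commute with each other. They commute with $E_a$, because $E_aF_a=E_a$ and $E_a\Pi=0$, and because, given $c$, the operators $E_a$ and $F_b$ act on different factors of a product. Likewise they commute with $E_b$.

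So the form $\langle h_af,h_bf\rangle$ splits over the ranges of
$$\Pi,\qquad (I-\Pi)(I-F_a),\qquad (I-\Pi)F_a(I-F_b),\qquad R:=(I-\Pi)F_aF_b.$$
On the first range $h_a=h_b=I$. On the second $h_a=I$, and on the third $h_b=I$. Therefore
$$\langle h_af,h_bf\rangle\ge\|\Pi f\|^2+\langle h_aRf,h_bRf\rangle .$$
Within a block, $R$ is conditional expectation given $(r,c)$.

If $|B|\ne2$, each combination of $r$ and $c$ arises from exactly one $B$. The block is then the product $\{(r,S_a)\}\times\{(c,S_b)\}$. So $h_a$ and $h_b$ commute there, and the block contributes a nonnegative amount to the last term.

Let $|B|=2$. Where $r\ne(1,1)$, the set $B$ is determined by $r$, so $h_bRf=0$. Similarly $h_aRf=0$ where $c\neq(1,1)$. Only the set $\mathcal C$ on which $B$ is a perfect matching remains. It contributes
$$|\mathcal C|\mu_a\mu_b\ge-\tfrac12|\mathcal C|\mu_a^2-\tfrac12|\mathcal C|\mu_b^2,$$
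where $\mu_a,\mu_b$ are the means of $h_af,h_bf$ on $\mathcal C$. Now $|\mathcal C|\mu_a^2$ is the squared norm of the projection of $h_af$ onto $\mathbf 1_{\mathcal C}$, and $\mathbf 1_{\mathcal C}$ lies in the range of $N_{ab}$. The same holds with $a$ and $b$ exchanged. Summing over blocks proves the lemma. ∎

**Lemma 6.** On a slice with $1\le p\le k-1$, let $N_{uv}$ project onto the indicator of $\{x_u\ne x_v\}$, and put $N=\sum_{u<v}N_{uv}$. Then $K-N\succeq I$ on functions of mean zero.

*Proof.* The case $k=2$ is immediate, so let $k\ge3$ and put $q=k-p$. As $N$ commutes with $S_k$, it acts on $V_\ell$ as a scalar $\nu_\ell\ge0$. Its range consists of quadratic polynomials, so $\nu_\ell=0$ for $\ell\ge3$.

For $V_1$, take $g=\sum_uc_ux_u$ with $\sum_u c_u=0$. Then
$$\mathbb Eg^2=\frac{pq}{k(k-1)}\sum_uc_u^2,\qquad \Pr(x_u\ne x_v)=\frac{2pq}{k(k-1)},\qquad \mathbb E[g\mid x_u\ne x_v]=\frac{(k-2p)(c_u+c_v)}{2(k-2)}.$$
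Since $\sum_{u<v}(c_u+c_v)^2=(k-2)\sum_uc_u^2$, we obtain
$$\nu_1=\frac{(k-2p)^2}{2(k-2)}\le \frac k2-1,$$
whereas $K=k/2$ on $V_1$.

If $V_2$ occurs, then $p,q\ge2$, so $\nu_0=pq\ge k$. Since $\operatorname{tr}N=\binom k2$ and $\dim V_2=\binom k2-k$, we get $\nu_2\le1$. On $V_2$ we have $K=k-1\ge3$. ∎

*Proof of Theorem 1.* Sum Lemma 5 over ordered disjoint pairs. Use $\Pi_{ab}f=\Pi_{ab}h_af$, and apply Lemma 6 on every fibre. This gives
$$\sum_{(a,b)}\langle h_af,h_bf\rangle\ge\sum_a\Big\langle h_af,\Big(K_a-\sum_bN_{ab}\Big)h_af\Big\rangle\ge\langle f,Hf\rangle .$$
With (2) and Lemma 4 we get $H^2\succeq2H$. Every switch stays within some fibre, so the kernel of $H$ consists of the constants. By (1), $\lambda(\mathbf d)\ge2$.

The switch graph of $(2,2,1,1)$ is a single edge, which has gap 2. Adding $n-4$ dominating vertices does not change the switch graph.

Finally, $P$ holds with probability at least $1/3$, so its eigenvalues are at least $-1/3$, and $P_4$ is lazy. The mixing bounds follow from (F1) and $|\Omega|\le\min(M^{M/2},2^{n^2/2})$. ∎

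## 3. Proof of Theorem 2

We couple two copies of the chain so that they stay one switch apart, while that switch becomes nearly uniform given the trajectory of the first copy. The second copy then resembles the first with one extra step, and laziness makes an extra step negligible. Contraction over long time blocks was used for random transpositions in [BS], with a different coupling.

Put $\kappa=\sqrt{J/M}\ge M^{-1/2}$. By taking $C_0$ large, we may assume that $\kappa$ is small and $M$ is large. For every graph in $\Omega$ and every vertex $x$,
$$d_x\le J,\qquad \sum_{w\sim x}d_w\le J=\kappa^2M. \tag{3}$$

Call a cell $xy$ *heavy* if $d_xd_y>\kappa M$, and *light* otherwise. Call a vertex *small* if its degree is at most $\kappa M/\Delta$. Every cell containing a small vertex is light. At most $\Delta/\kappa$ vertices are not small, so
$$\sum_{x\text{ not small}}d_x\le(1/\kappa+1)J\le2\kappa M. \tag{4}$$

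**Lemma 7.** If $G,G'\in\Omega$ differ in at most 12 cells, they are joined by $O(1)$ switches, each changing at most one heavy cell. If all cells of $G\triangle G'$ are light, these switches change only light cells.

*Proof.* Let $k=|G\setminus G'|\le6$. By (3) and (4) we can greedily choose an induced matching of $k$ edges of $G$ whose endpoints are small and are neither equal nor adjacent to any vertex of $G\triangle G'$. Call these endpoints *helpers*.

For each $xx'\in G\setminus G'$, take its own helper edge $yy'$ and switch $xx',yy'$ to $xy,x'y'$. Each vertex of $G\triangle G'$ now has as many helpers attached as its degree in $G'\setminus G$. For each $xx'\in G'\setminus G$, take helpers $y,y'$ attached to $x,x'$ and switch $xy,x'y'$ to $xx',yy'$. The helpers now induce a perfect matching, and at most $k-1$ switches among them restore the original one.

Each switch changes at most one cell that contains no helper, and that cell lies in $G\triangle G'$. ∎

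### The coupling

Give each vertex $x$ a set of $d_x$ *points*. A *configuration* is a perfect matching $X$ of the $M$ points whose projection $G(X)$ to the vertices is a simple graph. For a permutation $\tau$ of the points, let $\tau*X$ equal $\tau X$ if this is a configuration, and $X$ otherwise. We regard functions on $\Omega$ as functions of configurations.

If a transposition changes $G(X)$, it performs a switch, and each switch arises from exactly two transpositions. So applying a uniform transposition projects to a Markov kernel $Q$ on $\Omega$, and
$$P=(1-\theta)I+\theta Q,\qquad \theta=\frac{M(M-1)}{12m_2}\in\Big[\frac23,\frac34\Big].$$

The coupled state is $(X,Y,\sigma)$, with $X,Y$ configurations and $\sigma$ a transposition. In one step, let $\tau$ be a uniform transposition with probability $\theta$, and the identity otherwise. Toss an independent fair coin and put
$$(\tau',\sigma^+)=\begin{cases}(\tau,\ \tau\sigma\tau)&\text{on heads},\\ (\sigma\tau\sigma,\ \sigma)&\text{on tails}.\end{cases}$$
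The new state is $(X^+,Y^+,\sigma^+)$, where $X^+=\tau*X$ and $Y^+=\tau'*Y$. Given the past, $\tau'$ has the same law as $\tau$, so both graphs move according to $P$. In both cases $\tau'\sigma=\sigma^+\tau$.

Call the state *regular* if $Y=\sigma X$ and the difference $\Phi=G(X)\triangle G(Y)$ is nonempty and has at most one heavy cell. A step from a regular state is

* a *success* if $\Phi$ has a heavy cell and the new difference $\Phi^+$ has none;
* *neutral* if the new state is regular and $\Phi^+$ has the same heavy cells as $\Phi$;
* a *failure* otherwise.

In every case $|\Phi^+|\le12$.

**Lemma 8.** From a regular state,
$$\Pr(\text{failure})\le C\kappa\big(1/M+\Pr(\text{success})\big).$$
If $\Phi$ has a heavy cell, then $\Pr(\text{success})\ge1/(3M)$.

*Proof.* Let $D$ be the four points on which $X$ and $Y$ differ. They lie on four distinct vertices. Call a point $b$ *generic* if $b$ and its $X$-partner $b'$ lie on small vertices that are neither equal nor adjacent to those four. By (3) and (4), all but $O(\kappa M)$ points are generic. If $\tau$ is the identity, the step is neutral.

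*Case 1: $\tau=(a\,b)$ with $a\in D$.* The transpositions with $b$ not generic have total probability $O(\kappa/M)$, so let $b$ be generic. Then $\tau'$ also exchanges $b$ with a point of $D$. Both moves are accepted, so $Y^+=\sigma^+X^+$.

The matchings $X^+$ and $Y^+$ agree outside $D\cup\{b,b'\}$, and these six points lie on distinct vertices. Inside $D$, the only pair of $X^+$ comes from $X$ and the only pair of $Y^+$ comes from $Y$. Hence $\Phi^+\neq\emptyset$. Each cell of $\Phi^+\setminus\Phi$ contains a small vertex. So the step is not a failure.

If $\Phi$ has a heavy cell, let $a$ be a point of the pair that projects to it. Heads together with any generic $b$ is then a success. This has probability at least $\frac12\theta\,(M/2)/\binom M2\ge1/(3M)$.

*Case 2: $\tau$ is disjoint from $D$.* Now $\tau'=\tau$ and $\sigma^+=\sigma$, and the same new pairs are proposed in both copies. If neither new pair lies over a cell of $\Phi$, both copies accept or both reject, and the step is neutral. At most $2d_xd_y$ transpositions propose a given cell $xy$. So those proposing a light cell of $\Phi$ have total probability $O(\kappa/M)$.

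It remains to treat proposals of a heavy cell $xy\in\Phi$. By symmetry, assume $xy\notin G(Y)$. Such a proposal replaces edges $xx',yy'$ of $G(Y)$ by $xy,x'y'$. There are $d_xd_y$ choices of $(x',y')$, each corresponding to two transpositions. Call a choice *clean* unless one of the following holds. The counts use (3) and Markov's inequality.

* The vertices $x',y'$ are equal or adjacent: at most $2J$ choices.
* One of them carries a point of $D$: at most $8J$ choices.
* The cell $x'y'$ is heavy: at most $J^2/(\kappa M)\le J$ choices.
* The cell $xx'$ or $yy'$ is heavy: at most $2d_xd_yJ/(\kappa M)=2\kappa d_xd_y$ choices.

Since $J<\kappa d_xd_y$, at most a $13\kappa$ fraction of the choices are not clean. For a clean choice, both transpositions are disjoint from $D$, the copy $X$ rejects, and $Y$ accepts. Then
$$\Phi^+=(\Phi\setminus\{xy\})\cup\{xx',yy',x'y'\},$$
which is a success. So the choices that are not clean have total probability $O(\kappa)\Pr(\text{success})$. ∎

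Put $T=\lceil6M\log M\rceil$ and $\xi=\kappa\log M$. Start from a regular state, and let $\zeta$ be the time of the first step that is not neutral. Summing Lemma 8 over time gives
$$\Pr(\zeta\le T\text{ and step }\zeta\text{ is a failure})\le C\kappa(T/M+1)=O(\xi). \tag{5}$$

### Contraction

Let $\operatorname{osc}\varphi$ be the maximum of $|\varphi(G)-\varphi(G')|$ over pairs with $|G\triangle G'|\le12$. Call a switch *light* if its four cells are light.

**Lemma 9.** Suppose $\operatorname{osc}(P^s\varphi)\le\Lambda$ for all $s\ge0$. If $G,G'$ differ by a light switch, then $|P^T\varphi(G')-P^T\varphi(G)|=O(\xi\Lambda)$.

*Proof.* We first show that
$$P^T\varphi(G')-P^TQ\varphi(G)=O(\xi\Lambda). \tag{6}$$
Start the coupling in a regular state with $G(X_0)=G$ and $G(Y_0)=G'$. Step $\zeta$ cannot be a success, so $\Pr(\zeta\le T)=O(\xi)$ by (5). As $P$ and $Q$ commute,
$$P^{T-t}\varphi(Y_t)-QP^{T-t}\varphi(X_t)$$
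is a martingale. If $\zeta\le T$, its absolute value at time $\zeta$ is at most $2\Lambda$. If $\zeta>T$, then $Y_T=\sigma_T*X_T$. Also $|\varphi(\sigma*X)-Q\varphi(X)|\le2\Lambda$ for every transposition $\sigma$ and every $X$. By optional stopping, the left side of (6) equals
$$\mathbb E\big[\varphi(\sigma_T*X_T)-Q\varphi(X_T)\big]+O(\xi\Lambda). \tag{7}$$

Condition on $\tau_1,\dots,\tau_T$. This determines $X_T$ but not the coins. The conditional law $\nu_t$ of $\sigma_t$, viewed on the slice of 2-subsets of the points, satisfies $\nu_t=(\nu_{t-1}+\tau_t\nu_{t-1})/2$. We use the usual $\ell^2$ computation for averaging processes (cf. [AL]). For $\mu$ of mean zero, (F2) gives
$$\mathbb E\Big\|\frac{\mu+\tau\mu}{2}\Big\|^2=\|\mu\|^2-\frac{\theta}{\binom M2}\langle\mu,K\mu\rangle\le\Big(1-\frac{2}{3M}\Big)\|\mu\|^2 .$$
Hence $\mathbb E\|\nu_T-\mathrm{unif}\|_1\le Me^{-T/(3M)}\le1/M$. The expression inside the expectation in (7) has mean zero when $\sigma_T$ is uniform. So that expectation is $O(\Lambda/M)$, which proves (6).

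Put $g=(Q-I)\varphi$, so that $\|g\|_\infty\le\Lambda$. Then (6) reads
$$P^T\varphi(G')-P^T\varphi(G)=P^Tg(G)+O(\xi\Lambda).$$
Exchange $G$ and $G'$ and subtract. Then apply (6) to $g$, which satisfies the hypothesis with $2\Lambda$. We obtain
$$2\big(P^T\varphi(G')-P^T\varphi(G)\big)=P^Tg(G)-P^Tg(G')+O(\xi\Lambda)=-P^T(Q-I)g(G)+O(\xi\Lambda).$$
Finally, $P^T=\sum_kb_kQ^k$, where the $b_k$ are the $\mathrm{Bin}(T,\theta)$ probabilities. Therefore
$$\|P^T(Q-I)g\|_\infty\le\Lambda\sum_k|b_{k-1}-b_k|=2\Lambda\max_kb_k=O(\Lambda T^{-1/2})=O(\xi\Lambda).\qquad∎$$

*Proof of the upper bound.* Fix $f:\Omega\to[0,1]$. Let $A(t)$ be the supremum of $|P^sf(G)-P^sf(G')|$ over $s\ge t$ and light switches $GG'$. Define $B(t)$ in the same way over switches with at most one heavy cell. By Lemma 7, $\operatorname{osc}(P^sf)\le CB(t)$ for $s\ge t$. So Lemma 9 gives
$$A(t+T)\le C\xi B(t). \tag{8}$$

Next, start the coupling from a switch with one heavy cell. For $s\ge t$, stop the martingale $P^{s+T-r}f(X_r)-P^{s+T-r}f(Y_r)$ at $r=\min(\zeta,T)$. By Lemma 7, its absolute value is then at most $CA(t)$ after a success, and at most $CB(t)$ in any case. By Lemma 8, $\Pr(\zeta>T)\le e^{-T/(3M)}\le M^{-2}$. Together with (5), this gives
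$$B(t+T)\le CA(t)+C\xi B(t). \tag{9}$$

By (8) and (9), $B(t+2T)\le C\xi B(t)$. Also $B(0)\le1$, and the switch graph has diameter at most $M$. So for $k\ge1$ and $C_0$ large, any two values of $P^{2kT}f$ differ by at most $CM(C\xi)^k\le M\eta^k$. This bounds the total variation distance at time $2kT$, and $2T\le13M\log M$. ∎

*Proof of the lower bound.* Start from a configuration $X_0$ with graph $G_0$. Let $U_t$ count the pairs of $X_0$ that are disjoint from all of $\tau_1,\dots,\tau_t$. Then $|G(X_t)\cap G_0|\ge U_t$.

One step hits a given pair with probability $q=\theta(2M-3)/\binom M2\le3/M$. It hits two given pairs with probability $4\theta/\binom M2\le q^2$. So the survival events are negatively correlated, and $\operatorname{Var}U_t\le\mathbb EU_t$. For $t\le\frac M8\log\frac MJ$ we have $\mathbb EU_t\ge\frac M2e^{-4t/M}\ge\kappa M/2$. Chebyshev's inequality gives
$$\Pr\big(|G(X_t)\cap G_0|\ge\kappa M/4\big)\ge1-8/(\kappa M)\ge 1-8\kappa .$$

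By (3), a graph containing $xy$ admits at least $M/2$ switches removing it. Any graph admits at most $d_xd_y$ switches creating it. So a uniform $G$ contains $xy$ with probability at most $2d_xd_y/M$, and (3) gives $\mathbb E|G\cap G_0|\le J$. Thus $\Pr(|G\cap G_0|\ge\kappa M/4)\le4\kappa$. The distance from uniform at time $t$ is therefore at least $1-12\kappa>1/4$. ∎

## 4. Proof of Theorem 3

Now let $\Omega$ be the set of $n\times n$ zero-one matrices with zero diagonal and the prescribed row and column sums. Label the vertices so that **the row sums are nondecreasing**. Write $e_{xy}$ for a matrix unit. A *move* is a switch or the reversal of an induced directed triangle.

We use a multicommodity flow based on pairings, as in [CDG]. Earlier flow arguments needed stability to count defective encodings. We avoid this by flipping each alternating trail from two ends that are kept in the same row. Each defect then lies between a row of smaller or equal sum and a row of larger or equal sum, and can be repaired locally. The two ends are synchronised by the mountain-climbing lemma, which Dyer, Jerrum and Müller [DJM] used for perfect matchings in monotone graphs.

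### Local moves

The next two lemmas are essentially known [BM, L, G]. We prove the forms we need.

**Lemma 10.** If $X,Y\in\Omega$ differ in $s$ entries, they are joined by at most $s/2$ moves, all within the smallest submatrix containing those entries.

*Proof.* Orient each off-diagonal entry from its row to its column if it is 1, and the other way if it is 0. The difference is an edge-disjoint union of directed cycles. We show by induction that a cycle of length $2\ell$ can be reversed in at most $\ell-1$ moves. For $\ell=2$ this is a switch.

An off-diagonal chord splits a longer cycle into two cycles with $\ell_1+\ell_2=\ell+1$. One is directed, and the other becomes directed once the first is reversed, so induction applies. Each row of the cycle has $\ell-2$ chords, at most one of them diagonal. So if every chord is diagonal, then $\ell=3$, and reversing the cycle is a triangle reversal. ∎

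**Lemma 11.** Let $X$ induce a directed triangle on $U$. Then one of the following holds.

* The triangle can be reversed by at most four switches, using at most one further row and one further column.
* $U$ is *frozen*: all members of $\Omega$ agree on the entries between $U$ and its complement.

*Proof.* Let the triangle have arcs $ab,bc,ca$. Suppose some $y\notin U$ receives an arc from $a$ but not from $b$ or $c$. Use the switches
$$(ay,bc)\to(ac,by),\qquad(by,ca)\to(ba,cy),\qquad(cy,ab)\to(cb,ay).$$
Up to rotation, transposition and complementation, this handles every outside row or column that is not constant on $U$.

Otherwise, split the outside rows into $R_0,R_1$ and the outside columns into $C_0,C_1$, according to their constant value on $U$. Suppose there is an arc $xy$ in $R_0\times C_0$. Use $(ab,xy)\to(ay,xb)$, then the first two switches above, then $(cy,xb)\to(cb,xy)$. An off-diagonal zero in $R_1\times C_1$ is handled by complementation.

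In the remaining case, $X$ is 1 on the off-diagonal part of $R_1\times(U\cup C_1)$ and 0 on $(U\cup R_0)\times C_0$. The sum over the first rectangle minus the sum over the second is determined by the margins, and $X$ makes it as large as possible. So every member of $\Omega$ agrees with $X$ on both rectangles. The same argument applies to $(U\cup R_1)\times C_1$ and $R_0\times(U\cup C_0)$. Hence $U$ is frozen. ∎

A frozen triple induces a directed triangle in every realisation, so no switch changes an entry inside it. Distinct frozen triples are disjoint, since the entries inside one are not constant on $\Omega$. Reversing a frozen triangle commutes with all switches.

By Lemmas 10 and 11, the components of the switch graph therefore correspond to the orientations of the frozen triangles, and they are all isomorphic.

### Repairing defects

Call an integer matrix $W$ *tame* if it has the prescribed margins and
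$$W=B+\epsilon\, e_{vw}-\epsilon' e_{vw'},\qquad \epsilon,\epsilon'\in\{0,1\},$$
where $B$ is a zero-one matrix with zero diagonal and the following hold.

* If $\epsilon=1$, there is a row $u>v$ with $u\ne w$ and $B_{uw}=0$.
* If $\epsilon'=1$, there is a row $u'<v$ with $B_{u'w'}=1$.

**Lemma 12.** A tame $W$ can be changed into a matrix $\rho(W)\in\Omega$ within the submatrix formed by the rows $v,u,u'$, the columns $w,w'$, and at most two further columns. If $W\in\Omega$, then $\rho(W)=W$.

*Proof.* Put $\chi_{xy}=1$ for $x\ne y$, and $\chi_{xx}=0$. The only possible violations of $0\le W\le\chi$ are an *excess* $W_{vw}=\chi_{vw}+1$ and a *deficit* $W_{vw'}=-1$. Consider two operations.

* Given an excess and a column $z$ with $W_{uz}=1$ and $W_{vz}<\chi_{vz}$, add $e_{uw}-e_{uz}+e_{vz}-e_{vw}$.
* Given a deficit and a column $z$ with $W_{vz}\ge1$ and $W_{u'z}<\chi_{u'z}$, add $e_{u'z}-e_{u'w'}+e_{vw'}-e_{vz}$.

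Each preserves the margins, removes its violation and creates no new one. The first leaves row $u'$ unchanged, and the second leaves row $u$ unchanged. Apply them while possible. Suppose that a violation remains and neither operation applies.

If there is an excess, put $D_z=W_{uz}-W_{vz}$. Then $\sum_zD_z\ge0$ because $u>v$. We have $D_w=-2$ if $w\ne v$, and $D_w=-1$ if $w=v$. Since the first operation does not apply, a positive term equals 1 and occurs only in column $v$ or in the column of a deficit. So there must also be a deficit.

If there is a deficit, put $D'_z=W_{vz}-W_{u'z}$. Then $\sum_zD'_z\ge0$ and $D'_{w'}=-2$. Among columns without a violation, only $z=u'$ can give a positive term, and that term is at most 1. So there must also be an excess.

Thus both violations are present, and no operation has been performed. Since the second operation does not apply with $z=w$, we have $D'_w=1+\chi_{vw}-\chi_{u'w}$. If $w=v$, this is 0 and $\sum_z D'_z<0$. So $w\ne v$.

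The columns $w$ and $u'$, whether equal or not, now contribute at most 2 in total to $\sum_z D'_z$. Hence $D'_z=0$ for all $z\notin\{w,w',u'\}$. Also $D_w=-2$ forces $w'\ne v$ and $W_{uv}=1$. Therefore $D'_v=0$, that is, $W_{u'v}=0$. Adding
$$(e_{vw'}-e_{vw})+(e_{u'v}-e_{u'w'})+(e_{uw}-e_{uv})$$
gives a member of $\Omega$. ∎

### The paths

Fix $X,Y\in\Omega$ and put $S=X+Y$. Call an entry *free* if $S=1$ there. A row or column with $2k$ free entries has $k$ of them in $X$ and $k$ in $Y$. A *pairing* $\psi$ chooses a bijection between these two sets in every row and every column. The number of pairings is the product $N(S)$ of the corresponding factorials $k!$, and it depends only on $S$.

We regard $\psi$ as a set of unordered pairs of entries. It splits the free entries into closed trails, which alternate between row pairs and column pairs. Order the trails by their lexicographically first entries. Flipping them in this order turns $X$ into $Y$.

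Let $Z\in\Omega$ be the matrix just before a given trail is flipped. The column pairs of the trail, in cyclic order, are $\{(u_{t-1},w_t),(u_t,w_t)\}$ for $1\le t\le\ell$, with $Z_{u_{t-1}w_t}=1$ and $Z_{u_tw_t}=0$. Choose the start so that $u_0=u_\ell$ is the smallest row of the trail. Flipping the trail adds the $\ell$ *hops* $e_{u_tw_t}-e_{u_{t-1}w_t}$.

Write each hop as a telescoping sum of unit steps $e_{v\pm1,w_t}-e_{v,w_t}$, passing monotonically through all rows from $u_{t-1}$ to $u_t$. This gives matrices $D_1,\dots,D_T$ with $T\le(n-1)\ell$, and a closed walk $h(0),\dots,h(T)$ on the rows with steps $\pm1$. Let $s$ be a time at which $h$ is largest. It is a boundary between two hops.

A *position* is a pair of integers $(\alpha,\beta)\in[0,s]\times[s,T]$ with $h(\alpha)=h(\beta)$. Two positions are adjacent if both coordinates differ by exactly one.

**Lemma 13 (mountain climbing).** There is a simple path of positions from $(s,s)$ to $(0,T)$.

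*Proof.* Let $p_\pm$ count the neighbours of $\alpha$ in $[0,s]$ at height $h(\alpha)\pm1$. Define $q_\pm$ likewise for $\beta$ in $[s,T]$. The degree of $(\alpha,\beta)$ is $p_+q_++p_-q_-$.

If both coordinates are interior, then $p_++p_-=q_++q_-=2$, so the degree is even. If exactly one is an endpoint, the common height is extreme and the degree is 2. The remaining positions are $(s,s)$ and $(0,T)$, each of degree 1. As the only vertices of odd degree, they lie in the same component. ∎

Fix such a path. It has at most $(n\ell)^2$ steps. To a position attach the matrix
$$W=Z+\sum_{\alpha<r\le\beta}D_r.$$
It has the prescribed margins because $h(\alpha)=h(\beta)$. The first matrix on the path is $Z$, and the last is $Z$ with the trail flipped.

Consider a step of the path, from $W$ at height $v$ to $W^+$ at height $v^+=v\pm1$. During this step $\alpha$ moves within a hop $i$, and $\beta$ moves within a hop $j>i$. Let $B$ be $Z$ plus all hops strictly between $i$ and $j$. Then
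$$W=B+(e_{u_iw_i}-e_{vw_i})+(e_{vw_j}-e_{u_{j-1}w_j}), \tag{10}$$
and the same formula with $v^+$ gives $W^+$.

**Lemma 14.** Both $W$ and $S-W$ are tame. The rows $u,u'$ can be taken among $u_{i-1},u_i,u_{j-1},u_j$, and the columns $w,w'$ among $w_i,w_j$.

*Proof.* If $v$ is an end row of hop $i$, the first bracket in (10) is zero or the whole hop, and we absorb it into $B$. Otherwise we absorb only $e_{u_iw_i}$. Both entries of hop $i$ then equal 1, and one of them lies in a row less than $v$. This is the condition required for the term $-e_{vw_i}$.

Treat the second bracket in the same way. If $v$ is interior to hop $j$, absorb only $-e_{u_{j-1}w_j}$. Both entries of hop $j$ then equal 0. They are off-diagonal, and one lies in a row greater than $v$. This is the condition required for the term $+e_{vw_j}$.

The matrix $B'$ obtained after absorbing is $Z$ with some free entries flipped, so $W$ is tame. The matrix $S-B'$ is also zero-one with zero diagonal, and it has the opposite values on free entries. The defects of $S-W$ have the opposite signs. So $S-W$ is tame, with the roles of the two hops exchanged. ∎

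Fix repairs $\rho(W)$ and $\rho(S-W)$ once for each position. A defect arises only from a hop whose interior contains $\alpha$ or $\beta$, so these repairs are compatible with both steps at that position.

The *window* of a step is the submatrix with rows $u_{i-1},u_i,u_{j-1},u_j,v,v^+$, and with columns $w_i,w_j$ together with the further columns used to repair $W$, $W^+$ and $S-W$. It has at most 6 rows and 8 columns. Outside the window,
$$\rho(W)=\rho(W^+)=B,\qquad \rho(S-W)=S-B. \tag{11}$$

By Lemma 10, we can join $\rho(W)$ to $\rho(W^+)$ by $O(1)$ moves inside the window. By Lemma 11, we can replace each reversal of a non-frozen triangle by at most four switches. Concatenating over all steps and trails gives a walk $\Gamma(X,Y,\psi)$ from $X$ to $Y$, made of switches and frozen reversals. Its length is $O(n^2m^2)$, since the values of $\ell$ sum to at most $m$. Give this walk weight $1/N(S)$, so that the walks from $X$ to $Y$ have total weight 1.

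### Congestion

**Lemma 15.** The total weight of the walks through a given move $Z_1\to Z_2$, counted with multiplicity, is $O(n^{14}|\Omega|)$.

*Proof.* Consider a triple $(X,Y,\psi)$ and a step that uses the move. A step uses it $O(1)$ times. Enlarge the window by at most one row and one column, as allowed in Lemma 11, so that $Z_1=Z_2=B$ outside it. Record the following data.

1. The matrix $\rho(S-W)$. There are at most $|\Omega|$ choices.
2. The enlarged window. It has at most 7 rows and 9 columns, and the move identifies at least two of each. There are $O(n^{12})$ choices.
3. The entries of $B$ and $S$ in the window, and which of its rows and columns are $u_{i-1},u_i,u_{j-1},u_j,v,v^+,w_i,w_j$. There are $O(1)$ choices.
4. Whether $j=i+1$ and, if not, the columns $w_{i+1}$ and $w_{j-1}$. There are $O(n^2)$ choices.

By (11), the record and $Z_1$ determine $B$ and $S$.

The matrix $B$ takes different values on the two entries of every pair of $\psi$, with two exceptions when $j>i+1$. The exceptions are
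$$\{(u_i,w_i),(u_i,w_{i+1})\}\qquad\text{and}\qquad\{(u_{j-1},w_{j-1}),(u_{j-1},w_j)\},$$
and both are known from the record. In each row and column, the rest of $\psi$ is a bijection between the remaining free ones and free zeros of $B$. So at most $N(S)$ pairings are consistent with the record.

Given $\psi$, the record identifies the current trail, its direction, and the hops $i$ and $j$. Undoing the hops between them recovers $Z$. Undoing the earlier trails recovers $X$, and then $Y=S-X$. The two hops and the heights $v,v^+$ identify the step. Each record therefore accounts for weight $O(1)$. ∎

*Proof of Theorem 3.* Let $f:\Omega\to\mathbb R$ have mean $\bar f$. By Cauchy–Schwarz along each walk, and then Lemma 15,
$$2|\Omega|\,\|f-\bar f\|^2=\sum_{X,Y}\big(f(X)-f(Y)\big)^2\le Cn^{16}m^2\,|\Omega|\sum_{Z_1Z_2}\big(f(Z_1)-f(Z_2)\big)^2,$$
where the last sum is over switches and frozen reversals. This proves part 2.

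For part 1, take a function on one component of the switch graph. Extend it to $\Omega$ so that it is invariant under frozen reversals. Those moves then contribute nothing. Both $\|f-\bar f\|^2$ and the sum over switches are multiplied by the number of components. So each component has Laplacian gap at least $c/(n^{16}m^2)$.

The lazy chain performs each switch with probability $1/(m(m-1))$, and $|\Omega|\le m!$. The mixing bound follows from (F1). ∎
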